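\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\J}{\mathcal{J}}
\newcommand{\diver}{\operatorname{div}}

\begin{document}

\title[Optimal exponents for stable solutions]{The optimal H\"older and Sobolev exponents of stable solutions to $p$-Laplace equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study stable solutions of $-\Delta_pu=f(u)$ in a ball of $\R^n$, with $f\geq0$. Cabr\'e, Miraglio, and Sanch\'on bounded them in $W^{1,p+\gamma}$ and, for $p\geq2$ and $n<p+4p/(p-1)$, in $C^\alpha$, with small exponents $\gamma$ and $\alpha$.

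We find the best exponents, endpoints included, in wide ranges of $n$ and $p$. Let $\beta=n-2-2\sqrt{(n-1)/(p-1)}$. The optimal H\"older exponent is $1-\beta/p$ in all the above dimensions with $n\geq\max\{11,\,5+(12(p-1))^{1/3}\}$. For $p>3/2$ and $n$ above an explicit threshold, the gradient lies in weak $L^{np/\beta}$, and this is optimal. When $p\geq4$, the latter result covers every dimension $n\geq p+4p/(p-1)$. No symmetry is assumed and the constants do not depend on $f$.
\end{abstract}

\maketitle

\section{Introduction}

Let $p\in(1,+\infty)$ and $f\in C^1(\R)$. This paper concerns the equation
\begin{equation}\label{eq}
-\Delta_pu=-\diver(|\nabla u|^{p-2}\nabla u)=f(u)\qquad\text{in }B_1\subset\R^n.
\end{equation}
We adopt the terminology of \cite{CMS}. A \emph{regular solution} is a weak solution $u\in W^{1,p}(B_1)$ with $f(u)\in L^\infty(B_1)$. It is \emph{stable} if
\begin{equation}\label{stab}
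\int_{B_1}\Big\{|\nabla u|^{p-2}|\nabla\xi|^2+(p-2)|\nabla u|^{p-4}(\nabla u\cdot\nabla\xi)^2-f'(u)\xi^2\Big\}\,dx\geq0
\end{equation}
for all $\xi\in\mathcal T_u$. For $p\geq2$, $\mathcal T_u$ is the completion of $C^1_c(B_1)$ under the norm $\big(\int\xi^2+|\nabla u|^{p-2}|\nabla\xi|^2\big)^{1/2}$. For $p<2$, it consists of the functions in $W^{1,2}_0(B_1)$ for which this norm is finite.

Extending the work of Cabr\'e, Figalli, Ros-Oton, and Serra \cite{CFRS} on the Laplacian, Cabr\'e, Miraglio, and Sanch\'on \cite[Theorem 1.1]{CMS} proved that, if $f\geq0$, stable regular solutions satisfy
\begin{equation}\label{CMS1}
\|\nabla u\|_{L^{p+\gamma}(B_{1/2})}\leq C\|u\|_{L^1(B_1)}
\end{equation}
in every dimension. They also proved
\begin{equation}\label{CMS2}
\|u\|_{C^\alpha(\overline B_{1/2})}\leq C\|u\|_{L^1(B_1)}
\end{equation}
when $p\geq2$ and $n<p+4p/(p-1)$, and when $p<2$ and $n<5p$. Here $\gamma$, $\alpha$, and $C$ are positive and depend only on $n$ and $p$. For $p\geq2$ the range of dimensions is sharp, but nothing of the kind is claimed for the exponents. The exponent $\alpha$ comes from a compactness argument, and $\gamma$ is of order $1/n$ for large $n$.

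Luo \cite{Luo} has extended these estimates to variable coefficients, in the same dimensions. For $p=2$, Cabr\'e \cite{C22} gave a quantitative proof of \eqref{CMS2}, and Peng, Zhang, and Zhou \cite{PZZ} obtained the endpoint Morrey estimates for $n\geq10$. Still for $p=2$, Huang, Zhou, and Zou \cite{HZZ} recently removed the sign condition on $f$ from the H\"older estimate and found explicit exponents. Their $\gamma$ is again of order $1/n$. They also announce the optimal integrability of $u$ itself for $n\geq11$.

Much more is known for radial solutions, thanks to Cabr\'e, Capella, and Sanch\'on \cite{CCS} and to Navarro and Villegas \cite{NV}. In that class the worst behavior is $|\nabla u|^p\sim|x|^{-\beta}$, where
\begin{equation}\label{beta}
\beta:=n-2-2k_*,\qquad k_*:=\sqrt{\frac{n-1}{p-1}}.
\end{equation}
An elementary computation gives
\begin{equation}\label{equiv}
n<p+\frac{4p}{p-1}\iff \beta<p\iff k_*<1+\frac2{p-1}.
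\end{equation}
Thus the best one can hope for is $\alpha=1-\beta/p$ and $p+\gamma<np/\beta$. Our purpose is to reach these values without any symmetry.

\subsection{Main results}
For $p>3/2$, set
\[
n_0(p):=1+(p-1)\left(\frac{2+\sqrt{(p-1)(2p+5)}}{2p-3}\right)^2.
\]
Our first theorem gives the optimal exponent in \eqref{CMS2}.

\begin{theorem}\label{thm_holder}
Let $p\geq2$ and $n<p+4p/(p-1)$. Assume that
\begin{equation}\label{condB}
n\geq11\quad\text{and}\quad 12(p-1)\leq(n-5)^3,
\end{equation}
or that $n\geq n_0(p)$. Let $u$ be a stable regular solution of \eqref{eq}, with $f\in C^1(\R)$ nonnegative.

Then,
\begin{equation}\label{holder}
\|u\|_{C^{\alpha}(\overline B_{1/2})}\leq C\|u\|_{L^1(B_1)}\qquad\text{with}\quad\alpha=1-\frac1p\left(n-2-2\sqrt{\frac{n-1}{p-1}}\right),
\end{equation}
where $C$ depends only on $n$ and $p$. The estimate is false for every larger exponent.
\end{theorem}

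For large $p$, estimate \eqref{CMS2} holds in about $p$ dimensions, and the theorem determines the optimal exponent in all but $O(p^{1/3})$ of them. The alternative $n\geq n_0(p)$ adds cases in dimensions $9$ and $10$, such as $n=10$ with $5<p\leq10$. For instance, the optimal exponent for $n=p=10$ is $2/5$. Under \eqref{condB}, the proof bounds the H\"older seminorm by $C\|\nabla u\|_{L^p(B_1)}$ for $f$ of any sign.

The second theorem gives the optimal exponent in \eqref{CMS1}. We write $\|g\|_{L^{s,\infty}}=\sup_{t>0}t\,|\{|g|>t\}|^{1/s}$.

\begin{theorem}\label{thm_grad}
Let $p>3/2$ and $n\geq n_0(p)$. Let $u$ be a stable regular solution of \eqref{eq}, with $f\in C^1(\R)$ nonnegative.

Then,
\begin{equation}\label{grad}
\|\nabla u\|_{L^{s,\infty}(B_{1/2})}\leq C\|u\|_{L^1(B_1)}
\end{equation}
with $s=np/\beta$, where $C$ depends only on $n$ and $p$. The estimate is false if $L^{s,\infty}$ is replaced by $L^s$. In particular, \eqref{CMS1} holds if and only if $p+\gamma<np/\beta$.
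\end{theorem}

Solving a quadratic inequality in $k_*$ shows that the hypothesis $n\geq n_0(p)$ is equivalent to
\begin{equation}\label{condA}
k_*^2+p-1\leq2(n-3-2k_*).
\end{equation}
Evaluating this at $k_*=1+2/(p-1)$, one finds $n_0(p)<p+4p/(p-1)$ for all $p\geq4$. For these $p$, Theorem \ref{thm_grad} therefore covers every dimension in which \eqref{CMS2} fails. Also, $n_0(p)\sim p/2$ as $p\to\infty$. The theorem is sharp in a part of the singular range $p<2$ as well, where the estimates of \cite[Section 6]{CMS} do not recover the radial ones.

Theorem \ref{thm_grad} is the case $c=2$, $k=k_*$ of a result valid for all $p>1$.

\begin{theorem}\label{thm_general}
Let $p>1$, and let $c>0$ and $k>0$ satisfy $3k<n-3$ and
\begin{equation}\label{ck}
(p-1)k^2\leq(n-1)\Big(c-\frac{c^2}4\Big),\qquad k^2+(p-1)\frac{c^2}4\leq c\,(n-3-2k).
\end{equation}
Let $u$ be a stable regular solution of \eqref{eq}, with $f\in C^1(\R)$ nonnegative.

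Then, \eqref{grad} holds with $s=np/(n-2-2k)$ and with $C$ depending only on $n$, $p$, $c$, and $k$.
\end{theorem}

If $n\geq4$, we may take $c$ small and then $k$ small, which gives some $s>np/(n-2)$. Hence, for $4\leq n\leq p+2$, \eqref{CMS2} holds with an exponent larger than $1-(n-2)/p$. This is within $2k_*/p$ of the one in \eqref{holder}. If $p<2$ and $n\geq7$, the pair $c=4(2-p)$, $k=\sqrt{c(n-3)}-c$ is admissible. Together with Theorem \ref{thm_grad} and Proposition \ref{prop_sharp} below, this shows that for every fixed $p>1$ the supremum of the admissible $\gamma$ in \eqref{CMS1} has exact order $n^{-1/2}$ as $n\to\infty$.

\subsection{Application: extremal solutions}
Let $f\in C^1([0,\infty))$ satisfy $f(0)>0$, $f'>0$, and $f(t)/t^{p-1}\to\infty$ as $t\to\infty$. Assume that $(f-f(0))^{1/(p-1)}$ is convex if $p\geq2$, and that $f$ is convex if $p<2$. The problem $-\Delta_pu=\lambda f(u)$ in $\Omega$, $u=0$ on $\partial\Omega$, has stable regular solutions $u_\lambda$ for $0<\lambda<\lambda^*$. They increase to the \emph{extremal solution} $u^*$; see \cite[Theorem 1.4]{CMS}.

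\begin{corollary}\label{cor}
Let $\Omega\subset\R^n$ be smooth, bounded, and strictly convex, and let $f$ be as above. If $p>3/2$ and $n\geq n_0(p)$, then $\nabla u^*\in L^{np/\beta,\infty}(\Omega)$.
\end{corollary}

\subsection{Remaining open questions}
The natural conjecture is that \eqref{grad} holds with $s=np/\beta$ whenever $p\geq2$ and $\beta>0$. This would contain \eqref{holder} in all the corresponding dimensions. We do not prove it in full. In particular, Theorem \ref{thm_holder} says nothing when $n\leq8$ or $p\leq4$. We also do not enlarge the range $n<5p$ in \eqref{CMS2} for $p<2$.

\subsection{Main ingredients in the proofs}
Let $\nu=\nabla u/|\nabla u|$, and let $x_T$ be the component of $x$ orthogonal to $\nu$. The test function of \cite{CFRS,CMS} is $(x\cdot\nabla u)|x|^{-a/2}$. The exponent in \eqref{holder} requires $a=n-\beta>n-p$, and then the resulting inequality has the wrong sign where $\nu$ is far from radial. We keep that function where $|x_T|$ is small compared with $|x\cdot\nu|$, and replace it elsewhere by a multiple of $|\nabla u|\,|x_T|^{1-a/2}$. The new second order terms are handled with two integral identities, one of which says that $\nu$ solves an equation of harmonic map type.

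For Theorem \ref{thm_general} we start, like Cabr\'e \cite{C19} and Miraglio \cite{Mir}, from the geometric form of stability and an integration by parts along the level sets. Their weight, a power of $|x|$, sees one point at a time. We use instead a power of the Riesz potential of an arbitrary set. To pass from curvature to gradient bounds we use the $P$-function $\frac{p-1}p|\nabla u|^p+F(u)$, where $F'=f$, which is familiar from Modica's estimate \cite{Mod}. That its gradient is controlled by the curvature terms is also used, for $p=2$, in \cite{HZZ}. We need in addition a universal lower bound for $F(u)$. It is proved by a De Giorgi iteration, in the spirit of the nondegeneracy result of Kamburov and Wang \cite{KW} for the one-phase problem.

\subsection{Structure of the paper}
Section \ref{sec_key} contains the key lemma. We apply it in Section \ref{sec_holder} to obtain the optimal decay of the energy, and in Section \ref{sec_higher} to obtain higher integrability. Section \ref{sec_proofs} gives the examples showing optimality and completes the proofs. The lower bound for $F(u)$ is proved in Appendix \ref{app}.

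\section{The key lemma}\label{sec_key}

From now on $q:=p-1$, $v:=|\nabla u|$, and $\mathcal R:=\{v>0\}$. Integrals involving $\nu$ are taken over $\mathcal R$. For a vector $z$ we write $z_\nu=z\cdot\nu$ and $z_T=z-z_\nu\nu$. We denote by $\nabla_T$ and $\diver_T$ the gradient and the divergence along the level sets of $u$. We set
\[
A=\nabla_T\nu,\qquad H=\operatorname{tr}A=\diver\nu,\qquad b=\partial_\nu\nu=\frac{\nabla_Tv}{v}.
\]
Thus $A$ is a symmetric operator on $\nu^\perp$, and $b\in\nu^\perp$. Finally,
\[
\langle y,z\rangle_q:=y_T\cdot z_T+q\,y_\nu z_\nu,\qquad |z|_q^2:=\langle z,z\rangle_q,\qquad|\nabla\nu|_q^2:=|A|^2+q|b|^2.
\]

We use two known facts. First, a regular solution belongs to $C^1(B_1)\cap C^2(\mathcal R)$, and
\begin{equation}\label{DS}
\int_{K\cap\mathcal R}v^{p-2}|D^2u|^2\,dx<\infty\qquad\text{for every compact }K\subset B_1;
\end{equation}
see \cite{DS} and \cite[Remark 2.2]{CMS}. Note that $v|\nabla\nu|\leq|D^2u|$. Second, if $u$ is stable, then
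\begin{equation}\label{SZ}
\int v^p|\nabla\nu|_q^2\,\eta^2\,dx\leq\int v^p|\nabla\eta|_q^2\,dx
\end{equation}
for all Lipschitz $\eta$ with compact support in $B_1$. This is the inequality of Sternberg and Zumbrun \cite{SZ}, in the form due to Farina, Sciunzi, and Valdinoci \cite{FSV}; see \cite[Theorem 1.8]{CMS}.

For a function $\eta$ and vector fields $X$, $Y$ orthogonal to $\nu$, define
\[
\J[\eta,X,Y]:=\eta^2|\nabla\nu|_q^2-|\nabla\eta|_q^2+\diver_TX+q\,b\cdot X+\sum_{i=1}^n\langle\nabla\nu_i,\nabla Y_i\rangle_q.
\]
By the product rule, for $0\leq\zeta\leq1$,
\begin{equation}\label{loc}
\big|\J[\zeta\eta,\zeta^2X,\zeta^2Y]-\zeta^2\J[\eta,X,Y]\big|\leq C\eta^2|\nabla\zeta|^2+C|\nabla\zeta|\big(|\eta||\nabla\eta|+|X|+|Y||\nabla\nu|\big).
\end{equation}

\begin{lemma}\label{lem_key}
Let $u$ be a stable regular solution of \eqref{eq}, with $f\in C^1(\R)$. Let $\eta$, $X$, $Y$ be Lipschitz functions of $(x,\nu(x))$ which vanish for $x$ outside a compact subset of $B_1$, with $X\cdot\nu=Y\cdot\nu=0$. Then,
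\[
\int v^p\,\J[\eta,X,Y]\,dx\leq0.
\]
\end{lemma}

\begin{proof}
Consider first any Lipschitz $\eta$, $X$, $Y$ with compact support in $\mathcal R$ and $X\cdot\nu=Y\cdot\nu=0$. Since $\nu\cdot\partial_\nu X=-b\cdot X$ and $\nabla_Tv^p=p\,v^pb$, we have
\[
\diver(v^pX)=v^p(\diver_TX+q\,b\cdot X),
\]
and this integrates to zero. Next, differentiating \eqref{eq} gives
\[
\int v^{p-2}\langle\nabla u_{x_i},\nabla\varphi\rangle_q\,dx=\int f'(u)u_{x_i}\varphi\,dx
\]
for Lipschitz $\varphi$ with compact support in $\mathcal R$. We take $\varphi=vY_i$ and add in $i$. The right-hand side vanishes because $\nu\cdot Y=0$. For the same reason,
\[
\sum_i\langle\nabla(v\nu_i),\nabla(vY_i)\rangle_q=v^2\sum_i\langle\nabla\nu_i,\nabla Y_i\rangle_q.
\]
Hence the last term of $\J$ also has zero integral against $v^p$, and \eqref{SZ} gives the claim.

For $\eta$, $X$, $Y$ as in the statement, $|\J|\leq C(1+|\nabla\nu|^2)$, so $v^p\J$ is integrable by \eqref{DS}. We apply the previous case to $(\zeta\eta,\zeta^2X,\zeta^2Y)$, where $\zeta=\min\{1,(v/\e-1)_+\}$. We have
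\[
v^p|\nabla\zeta|^2\leq4v^{p-2}|D^2u|^2\chi_{\{\e<v<2\e\}}.
\]
By \eqref{DS} and the Cauchy--Schwarz inequality, the error in \eqref{loc}, integrated against $v^p$, tends to zero as $\e\downarrow0$.
\end{proof}

\section{The optimal decay of the energy}\label{sec_holder}

In this section $r=|x|$, $k=k_*$, and $a=2+2k=n-\beta$. No sign is imposed on $f$.

\begin{lemma}\label{lem_decay}
Let $p\geq2$ and $n<p+4p/(p-1)$, and assume \eqref{condB}. Let $u$ be a stable regular solution of \eqref{eq}, with $f\in C^1(\R)$. Then,
\begin{equation}\label{decay}
\int_{B_{1/2}}v^p\,|x_T|^2\,r^{-a-2}\,dx\leq C\int_{B_1}v^p\,dx,
\end{equation}
where $C$ depends only on $n$ and $p$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} We fix the parameters. Let
\[
\mu:=\frac{n-5}{q},\qquad\vartheta:=\frac{k^2}\mu=\frac{n-1}{n-5}\in\Big(1,\frac53\Big],\qquad M:=n-1-a-\vartheta.
\]
The inequalities $11\leq n<q+5+4/q$ and $q\geq1$ force $q>5$. Thus $k<3/2$, by \eqref{equiv}, and $a<5$. We claim that
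\begin{equation}\label{param}
k(n-5-2k)\geq2\vartheta.
\end{equation}
Indeed, \eqref{condB} says that $k\geq k_0:=\sqrt{12\vartheta}/(n-5)$. The left-hand side of \eqref{param} is concave in $k$, so it suffices to check the inequality at $3/2$ and at $k_0$. At $3/2$ the left-hand side is at least $9/2>2\vartheta$. At $k_0$ the inequality reads $\vartheta\,(2+24(n-5)^{-2})^2\leq12$, which holds since $\frac53\cdot\frac{64}9<12$.

From \eqref{param} we deduce
\begin{equation}\label{two}
M>\frac{q\mu}{1+\mu}\qquad\text{and}\qquad M>\frac{q\mu+\vartheta^2}{\mu+a-\vartheta}.
\end{equation}
To see the first inequality, note that \eqref{param} means $(n-5-2k)\mu\geq2k$, that is, $n-5-2k\geq(n-5)/(1+\mu)$. Moreover, $M=n-5-2k+(2-\vartheta)>n-5-2k$. The second inequality follows from $M\mu>0$, $a>\vartheta$, and the identity
\[
M(a-\vartheta)-(q\mu+\vartheta^2)=2\big(k(n-5-2k)-2\vartheta\big).
\]

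\medskip
\textbf{Step 2.} Write $\rho=|x_T|$, so that $r^2=\rho^2+x_\nu^2$. For $x\neq0$ we choose
\[
W=\min\left\{\frac1r,\ \sqrt{\frac\mu{1+\mu}}\,\frac1\rho\right\}^a,\quad \eta=W^{1/2}\max\left\{|x_\nu|,\frac\rho{\sqrt\mu}\right\},\quad X=Wx_T,\quad Y=x_\nu X.
\]
These are locally Lipschitz functions of $(x,\nu)$ in $\{x\neq0\}$, and $W$ is comparable to $r^{-a}$. Both the minimum and the maximum switch on the set $\{\rho^2=\mu x_\nu^2\}$. Our goal is the pointwise bound
\begin{equation}\label{Jpos}
\J[\eta,X,Y]\geq c_0\,\rho^2r^{-a-2}\qquad\text{a.e. in }\mathcal R,
\end{equation}
for some $c_0=c_0(n,p)>0$.

We have
\begin{equation}\label{der}
\nabla_Tx_\nu=Ax_T,\qquad\partial_\nu x_\nu=1+b\cdot x_T,
\end{equation}
as well as $(\partial_ex_T)_T=e-x_\nu Ae$ for $e\perp\nu$, and $(\partial_\nu x_T)_T=-x_\nu b$. Therefore
\begin{align*}
\diver_TX&=W(n-1-x_\nu H)+\nabla_TW\cdot x_T,\\
\sum_i\nabla_T\nu_i\cdot\nabla_TY_i&=W\big(x_\nu H-x_\nu^2|A|^2+|Ax_T|^2\big)+x_\nu\nabla_TW\cdot Ax_T,\\
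b\cdot\partial_\nu Y&=W\big(b\cdot x_T+(b\cdot x_T)^2-x_\nu^2|b|^2\big)+x_\nu\,\partial_\nu W\,b\cdot x_T.
\end{align*}
When we add up, the terms with $H$ cancel and we obtain
\begin{equation}\label{Jform}
\begin{split}
\J={}&(\eta^2-x_\nu^2W)|\nabla\nu|_q^2-|\nabla\eta|_q^2\\
&+W\big(n-1+|Ax_T|^2+q(b\cdot x_T)^2+2q\,b\cdot x_T\big)\\
&+\nabla_TW\cdot(x_T+x_\nu Ax_T)+q\,x_\nu\,\partial_\nu W\,b\cdot x_T.
\end{split}
\end{equation}

\medskip
\textit{Case 1: $\rho^2\leq\mu x_\nu^2$.} Here $W=r^{-a}$ and $\eta=|x_\nu|r^{-a/2}$. Let $t=x_\nu/r$. By \eqref{der},
\begin{align*}
\frac{|\nabla\eta|_q^2}{W}={}&|Ax_T|^2+q(1+b\cdot x_T)^2-a\frac{x_\nu}{r^2}Ax_T\cdot x_T-aqt^2(1+b\cdot x_T)\\
&+\frac{a^2}4t^2\big(1+(q-1)t^2\big).
\end{align*}
The last line of \eqref{Jform} equals $-aW\big(1-t^2+x_\nu r^{-2}Ax_T\cdot x_T+qt^2\,b\cdot x_T\big)$. All terms containing $A$ or $b$ cancel, and we recover the integrand of \cite[Lemma 2.7]{CMS}:
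\begin{align*}
\frac{\J}W&=n-p-a+\Big(pa-\frac{a^2}4\Big)t^2-(q-1)\frac{a^2}4t^4\\
&=(1-t^2)\big(n-p-a+(q-1)(1+k)^2t^2\big).
\end{align*}
The factorization uses $qk^2=n-1$. Now $t^2\geq1/(1+\mu)\geq1/(1+k^2)$, so the last factor is at least $n-p-a+q-1=n-2-a>0$. This gives \eqref{Jpos}.

\medskip
\textit{Case 2: $\rho^2>\mu x_\nu^2$.} Here $W$ and $\eta$ are constant multiples of $\rho^{-a}$ and $\rho^{-k}$, and $\eta^2=W\rho^2/\mu$. Let $\tau=x_T/\rho$ and $b_\tau=b\cdot\tau$. From \eqref{der} and $\rho^2=r^2-x_\nu^2$ we get
\[
\nabla_T\rho=\tau-x_\nu A\tau,\qquad\partial_\nu\rho=-x_\nu b_\tau.
\]
Put $Z=|A\tau|^2+qb_\tau^2$, and note that $Z\leq|\nabla\nu|_q^2$. Then
\[
|\nabla\eta|_q^2=\vartheta W\big(1-2x_\nu A\tau\cdot\tau+x_\nu^2Z\big),
\]
and the last line of \eqref{Jform} equals $aW(x_\nu^2Z-1)$. Since $\eta^2\geq x_\nu^2W$, we find
\[
\frac\J W\geq M+\Lambda Z+2\vartheta x_\nu A\tau\cdot\tau+2q\rho\,b_\tau,\qquad\Lambda:=\Big(1+\frac1\mu\Big)\rho^2+(a-1-\vartheta)x_\nu^2.
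\]
Write $\rho^2=\mu x_\nu^2+z$ with $z>0$. Then $\Lambda=(\mu+a-\vartheta)x_\nu^2+(1+1/\mu)z>0$. Minimizing in $A\tau$ and $b_\tau$,
\[
\frac\J W\geq M-\frac{q\rho^2+\vartheta^2x_\nu^2}\Lambda=M-\frac{(q\mu+\vartheta^2)x_\nu^2+qz}{(\mu+a-\vartheta)x_\nu^2+(1+1/\mu)z}.
\]
The last quotient lies between the two quotients in \eqref{two}. Hence $\J\geq cW$ with $c>0$, and \eqref{Jpos} is proved.

\medskip
\textbf{Step 3.} Let $0\leq\zeta\leq1$ be supported in $B_{3/4}\setminus B_\e$, with $\zeta=1$ in $B_{1/2}\setminus B_{2\e}$ and $|\nabla\zeta|\leq C/r$. We apply Lemma \ref{lem_key} to $(\zeta\eta,\zeta^2X,\zeta^2Y)$. The right-hand side of \eqref{loc} is at most $Cr^{-a}(1+r^2|\nabla\nu|^2)$, and it is supported where $\nabla\zeta\neq0$. By \eqref{SZ},
\[
R^2\int_{B_{3R/4}}v^p|\nabla\nu|^2\,dx\leq C\int_{B_R}v^p\,dx\qquad\text{for }R\leq1.
\]
Therefore, \eqref{Jpos} gives
\[
c_0\int_{B_{1/2}\setminus B_{2\e}}v^p\rho^2r^{-a-2}\,dx\leq C\int_{B_1}v^p\,dx+C\e^{-a}\int_{B_{4\e}}v^p\,dx.
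\]
The last term tends to zero with $\e$, because $v$ is locally bounded and $a<n$.
\end{proof}

\section{Higher integrability}\label{sec_higher}

Throughout this section $c$ and $k$ satisfy the hypotheses of Theorem \ref{thm_general}, and constants may depend on them. Since $3k<n-3$, we can fix $m$ with
\begin{equation}\label{m}
\max\Big\{n-4,\ \frac{kn}{k+1}\Big\}<m<n-3.
\end{equation}
Given a measurable set $E\subset B_{1/4}$ of positive measure, let
\[
\Phi(x)=\int_E|x-y|^{-m}\,dy,\qquad\Psi(x)=\int_E|x-y|^{-m-2}\,dy.
\]
As $m+2<n$, the function $\Phi$ is positive and of class $C^2$ in $\R^n$.

\begin{lemma}\label{lem_riesz}
Let $u$ be a stable regular solution of \eqref{eq}, with $f\in C^1(\R)$. Then, for every $\lambda>0$,
\[
\int_{B_{1/2}\cap\{\Phi>\lambda\}}v^p\Big(|\nabla\nu|^2+\frac\Psi\Phi\Big)\,dx\leq C\Big(\frac{|E|}\lambda\Big)^{2k/m}\int_{B_1}v^p\,dx,
\]
where $C$ does not depend on $u$, $f$, $E$, or $\lambda$.
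\end{lemma}

\begin{proof}
Consider the vector field
\[
w:=-\frac{\nabla\Phi}{m\Phi}=\frac1\Phi\int_E\frac{x-y}{|x-y|^{m+2}}\,dy.
\]
At a point $x\in\mathcal R$, split $\Psi=\Psi_1+\Psi_2$, where
\[
\Psi_1=\int_E\frac{(x-y)_\nu^2}{|x-y|^{m+4}}\,dy,\qquad\Psi_2=\int_E\frac{|(x-y)_T|^2}{|x-y|^{m+4}}\,dy.
\]
Differentiating under the integral sign,
\[
\diver_Tw=(n-1)\frac{\Psi_1}\Phi+(n-3-m)\frac{\Psi_2}\Phi+m|w_T|^2.
\]
The Cauchy--Schwarz inequality gives $\Psi_1\geq\Phi w_\nu^2$ and $\Psi_2\geq\Phi|w_T|^2$. Hence, for $0\leq\e<1$,
\begin{equation}\label{divw}
\diver_Tw\geq(1-\e)\big((n-1)w_\nu^2+(n-3)|w_T|^2\big)+\e(n-3-m)\frac\Psi\Phi.
\end{equation}
Also, since $H^2\leq(n-1)|A|^2$, completing squares yields
\begin{equation}\label{squares}
|\nabla\nu|_q^2-cHw_\nu+cq\,b\cdot w_T\geq\e|\nabla\nu|_q^2-\frac{c^2}{4(1-\e)}\big((n-1)w_\nu^2+q|w_T|^2\big).
\end{equation}

We take $\eta=\min\{\Phi,\lambda\}^{k/m}$, $X=c\,\eta^2w_T$, and $Y=0$. Almost everywhere, $\nabla\eta=-\kappa\eta w$ with $\kappa=k\chi_{\{\Phi<\lambda\}}$. Using $\diver_T(w_T)=\diver_Tw-Hw_\nu$, we get
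\[
\eta^{-2}\J=|\nabla\nu|_q^2-cHw_\nu+cq\,b\cdot w_T+c\diver_Tw-q\kappa^2w_\nu^2-(\kappa^2+2c\kappa)|w_T|^2.
\]
In $\{\Phi<\lambda\}$ we use \eqref{divw} and \eqref{squares} with $\e=0$. They give
\[
\eta^{-2}\J\geq\Big((n-1)\Big(c-\frac{c^2}4\Big)-qk^2\Big)w_\nu^2+\Big(c(n-3-2k)-k^2-q\frac{c^2}4\Big)|w_T|^2,
\]
which is nonnegative by \eqref{ck}. In $\{\Phi\geq\lambda\}$ we have $\kappa=0$, and both inequalities in \eqref{ck} are strict when $k$ is replaced by $0$. We may thus fix a small $\e>0$ for which the coefficients of $w_\nu^2$ and $|w_T|^2$ remain nonnegative. In this set we obtain
\[
\J\geq\e\lambda^{2k/m}\Big(|\nabla\nu|_q^2+c(n-3-m)\frac\Psi\Phi\Big).
\]

Finally, let $\zeta$ be a cut-off function supported in $B_{3/4}$ with $\zeta=1$ in $B_{1/2}$. Outside $B_{1/2}$ we have $\Phi\leq4^m|E|$ and $|w|\leq4$. The right-hand side of \eqref{loc} is therefore at most $C|E|^{2k/m}$, and Lemma \ref{lem_key} concludes the proof.
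\end{proof}

The next lemma needs $f\geq0$, but not stability.

\begin{lemma}\label{lem_P}
Let $n\geq2$ and let $u$ be a regular solution of \eqref{eq}, with $f\in C^1(\R)$ nonnegative. Then, for a.e.\ $y\in B_{1/2}$,
\[
v^p(y)\leq C\int_{B_1}v^p\,dx+C\int_{B_{1/2}}\frac{v^p(x)|\nabla\nu(x)|}{|x-y|^{n-1}}\,dx,
\]
where $C$ depends only on $n$ and $p$.
\end{lemma}

\begin{proof}
Multiplying $u$ by a constant, we assume $\int_{B_1}v^p\,dx=1$. Let $t_0$ be a median of $u$ in $B_{1/2}$, and set
\[
F(t)=\int_{t_0}^tf,\qquad P=\frac qp\,v^p+F(u).
\]
The functions $(v^p-\e)_+$ are locally Lipschitz. Their gradients are dominated by $p\,v^q|D^2u|\chi_{\mathcal R}$, which is locally integrable by \eqref{DS}. Hence $P\in W^{1,1}(B_{1/2})$, and $\nabla P=0$ a.e.\ outside $\mathcal R$. In $\mathcal R$, equation \eqref{eq} reads $qv^{q-1}\partial_\nu v+v^qH=-f(u)$. It follows that
\[
\nabla P=v^p(q\,b-H\nu),\qquad\text{so}\qquad|\nabla P|\leq Cv^p|\nabla\nu|.
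\]
The set $S=B_{1/2}\cap\{u\leq t_0\}\cap\{v^p\leq4/|B_{1/2}|\}$ fills at least a quarter of $B_{1/2}$, and $P\leq C$ on $S$. By \cite[Lemma 7.16]{GT},
\[
P(y)\leq C+C\int_{B_{1/2}}|\nabla P(x)|\,|x-y|^{1-n}\,dx\qquad\text{for a.e. }y\in B_{1/2}.
\]
Lemma \ref{lem_F} gives $F(u)\geq-C$ in $B_{1/2}$. Thus $v^p\leq\frac pq(P+C)$ there, and the claim follows.
\end{proof}

\begin{proposition}\label{prop_E}
Let $u$ be a stable regular solution of \eqref{eq}, with $f\in C^1(\R)$ nonnegative. Then, for every measurable set $E\subset B_{1/4}$,
\begin{equation}\label{setbound}
\int_Ev^p\,dx\leq C|E|^{(2+2k)/n}\int_{B_1}v^p\,dx.
\end{equation}
\end{proposition}

\begin{proof}
Assume $|E|>0$ and $\int_{B_1}v^p\,dx=1$. For $0<i<n$ let $I_i(x)=\int_E|x-y|^{i-n}\,dy$. Splitting the integral at a radius $R$ and optimizing in $R$, as in Hedberg \cite{Hed}, we have
\[
I_i\leq C|E|^{i/n},\qquad I_i\leq CI_l^{\,i/l}\quad\text{for }0<i<l<n.
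\]
Let $j=n-m\in(3,4)$. Then $\Phi=I_j$ and $\Psi=I_{j-2}$, whence
\[
I_1^2\leq C\Psi^{\frac2{j-2}}=C\Psi\,\Psi^{\frac{4-j}{j-2}}\leq C\Psi\,\Phi^{\frac{4-j}j}=C\,\frac\Psi\Phi\,\Phi^{4/j}.
\]
Integrating the inequality of Lemma \ref{lem_P} over $E$, we deduce
\begin{align*}
\int_Ev^p\,dy&\leq C|E|+C\int_{B_{1/2}}v^p|\nabla\nu|\,I_1\,dx\\
&\leq C|E|+C\int_{B_{1/2}}v^p\Big(|\nabla\nu|^2+\frac\Psi\Phi\Big)\Phi^{2/j}\,dx.
\end{align*}
Since $\Phi\leq C|E|^{j/n}$, the layer cake formula and Lemma \ref{lem_riesz} bound the last integral by
\[
C|E|^{2k/m}\int_0^{C|E|^{j/n}}\lambda^{\frac2j-\frac{2k}m-1}\,d\lambda\leq C|E|^{\frac{2k}m+\frac2n-\frac{2kj}{mn}}=C|E|^{(2+2k)/n}.
\]
The integral in $\lambda$ converges because $m>kj$, by \eqref{m}. As $2+2k<n$, the term $C|E|$ obeys the same bound.
\end{proof}

\section{Optimality. Proofs of the main results}\label{sec_proofs}

The following examples are regularizations of the radial power profiles of \cite{CCS,NV}.

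\begin{proposition}\label{prop_sharp}
Let $p>1$ and assume $\beta>0$. Then, for each $\e\in(0,1/8)$ there is a radial stable regular solution $u_\e$ of \eqref{eq}, with a positive nonlinearity $f_\e\in C^1(\R)$, such that
\[
\|u_\e\|_{L^1(B_1)}\leq C,\qquad|\nabla u_\e(x)|=c_1|x|^{-\beta/p}\quad\text{for }2\e\leq|x|<1.
\]
The constants $C$ and $c_1>0$ do not depend on $\e$.
\end{proposition}

\begin{proof}
Choose a positive $g\in C^\infty((0,\infty))$ such that $g(r)=r$ for $r\leq1$ and $rg'/g\geq-\beta q/p$ everywhere, with equality for $r\geq2$. Let $U$ be a radial function with $U'=-v$, where $v=g^{1/q}$. Then $-\Delta_pU=g'+(n-1)g/r$. This function equals $n$ for $r\leq1$, and it is positive because $\beta q/p<n-1$. Since $U$ is strictly decreasing, in any given ball $B_R$ it solves $-\Delta_pU=f(U)$ for some positive $f\in C^1(\R)$.

We check that $U$ is stable in $B_R$. Differentiating the equation in $r$ gives
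\[
r^{1-n}\big(r^{n-1}qv^{p-2}v'\big)'+f'(U)v=(n-1)r^{-2}v^q.
\]
Hence, for $\xi=v\eta$ with $\eta\in C^1_c(B_R\setminus\{0\})$, the quadratic form in \eqref{stab} equals
\begin{equation}\label{radform}
\int v^p\Big(|\nabla_T\eta|^2+q\eta_r^2-\frac{n-1}{r^2}\eta^2\Big)\,dx.
\end{equation}
The weight $\omega=r^{n-1}v^p$ satisfies $(\omega/r)'\geq(n-2-\beta)\omega/r^2=2k_*\omega/r^2$. An integration by parts and the Cauchy--Schwarz inequality give, along each ray,
\[
k_*^2\int\omega\,\frac{\eta^2}{r^2}\,dr\leq\int\omega\,\eta_r^2\,dr.
\]
Since $qk_*^2=n-1$, \eqref{radform} is nonnegative. Next, $\beta>0$ implies $k_*<n-1$, that is, $q(n-1)>1$. Therefore
\[
\delta^{-2}\int_{B_\delta}v^{p-2}\,dx=C\delta^{n-1-1/q}\to0\qquad\text{as }\delta\downarrow0.
\]
By truncation and a cut-off near the origin, $C^1_c(B_R\setminus\{0\})$ is thus dense in $\mathcal T_U$, and $U$ is stable.

Finally, let $u_\e(x)=\e^{1-\beta/p}\big(U(|x|/\e)-U(1/\e)\big)$. It vanishes on $\partial B_1$ and satisfies $|\nabla u_\e|\leq c_1|x|^{-\beta/p}$, with equality for $|x|\geq2\e$. The $L^1$ bound follows from the Poincar\'e inequality, since $\beta<n$.
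\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_general}]
Taking $E=B_{1/4}\cap\{v>t\}$ in \eqref{setbound}, we get
\[
t^p|E|^{(n-2-2k)/n}\leq C\int_{B_1}v^p\,dx.
\]
That is, $\|\nabla u\|_{L^{s,\infty}(B_{1/4})}\leq C\|\nabla u\|_{L^p(B_1)}$. We apply this, rescaled, in the balls $B_{1/4}(z)$ with $z\in\overline B_{1/2}$. Estimate \eqref{CMS1}, rescaled to $B_{1/2}(z)$, bounds $\|\nabla u\|_{L^p(B_{1/4}(z))}$ by $C\|u\|_{L^1(B_1)}$. A finite covering gives \eqref{grad}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_grad}]
Take $c=2$ and $k=k_*$. The first condition in \eqref{ck} is an equality, and the second one is \eqref{condA}. By \eqref{condA}, the remaining hypothesis $3k<n-3$ follows once we know that $k^2+q>2k$. This is clear if $q>1$. If $q\leq1$, we write \eqref{condA} as $(2q-1)k^2\geq4k+q+4$, which forces $k>4$. Thus Theorem \ref{thm_general} applies.

For the solutions of Proposition \ref{prop_sharp}, $\int_{B_{1/2}}|\nabla u_\e|^{np/\beta}\,dx\to\infty$ as $\e\downarrow0$. This proves the optimality.
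\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_holder}]
We claim that
\begin{equation}\label{morrey}
\int_{B_\e(z)}v^p\,dx\leq C\e^{n-\beta}\int_{B_1}v^p\,dx\qquad\text{for }z\in B_{1/8}\text{ and }\e<1/100.
\end{equation}
If $n\geq n_0(p)$, this is \eqref{setbound} with $k=k_*$ and $E=B_\e(z)$.

Assume instead \eqref{condB}, and let $y_i=z+10\e e_i$ for $i=1,2$. Lemma \ref{lem_decay}, rescaled to $B_{1/2}(y_i)$, gives
\[
\int_{B_\e(z)}v^p\,\frac{|(x-y_i)_T|^2}{|x-y_i|^{n-\beta+2}}\,dx\leq C\int_{B_1}v^p\,dx.
\]
At every $x\in B_\e(z)\cap\mathcal R$ we have $|(e_1)_T|^2+|(e_2)_T|^2\geq1$. Hence $|(x-y_i)_T|\geq6\e$ for at least one $i$, while $|x-y_i|\leq11\e$ for both. Adding the two inequalities proves \eqref{morrey}.

By \eqref{equiv}, $\alpha=1-\beta/p$ is positive, and $\alpha<1$ since $\beta>0$ in both cases. Morrey's theorem \cite[Theorem 7.19]{GT} and \eqref{morrey} give $[u]_{C^\alpha(B_{1/16})}\leq C\|\nabla u\|_{L^p(B_1)}$. Rescaling, covering, and \eqref{CMS1} lead to $[u]_{C^\alpha(\overline B_{1/2})}\leq C\|u\|_{L^1(B_1)}$. The seminorm and the $L^1$ norm together control $\sup_{B_{1/2}}|u|$, so \eqref{holder} follows.

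Finally, the solutions of Proposition \ref{prop_sharp} satisfy $u_\e(2\e e_1)-u_\e(4\e e_1)=c_2\e^\alpha$ with $c_2>0$ independent of $\e$. Thus no larger exponent is possible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
As shown in the proofs of \cite[Corollary 1.2 and Theorem 1.5]{CMS}, the functions $u_\lambda$ are bounded in $L^1(\Omega)$, and in $L^\infty$ in a fixed neighborhood of $\partial\Omega$, uniformly in $\lambda$. The $C^{1,\vartheta}$ estimates up to the boundary used there bound $\nabla u_\lambda$ uniformly in a smaller neighborhood. In the rest of $\Omega$ we apply Theorem \ref{thm_grad}. Hence $\nabla u_\lambda$ is bounded in $L^{np/\beta,\infty}(\Omega)$, and the bound passes to the weak limit $\nabla u^*$.
\end{proof}

\appendix
\section{A lower bound for the potential}\label{app}

\begin{lemma}\label{lem_F}
Let $n\geq2$ and let $u$ be a regular solution of \eqref{eq}, with $f\in C^1(\R)$ nonnegative and $\int_{B_1}v^p\,dx=1$. Assume that $|\{u\geq t_0\}\cap B_{1/2}|\geq|B_{1/2}|/2$, and let $F(t)=\int_{t_0}^tf$. Then, $F(u)\geq-C$ in $B_{1/2}$, where $C$ depends only on $n$ and $p$.
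\end{lemma}

\begin{proof}
By the Poincar\'e inequality, $\|(t_0-u)_+\|_{L^p(B_1)}\leq C$. Since $f\geq0$, the functions $(t-u)_+$ are $p$-subharmonic. The local boundedness estimate for subsolutions (see \cite{Lind}) gives $t_0-u\leq C$ in $B_{3/4}$.

For $\lambda\geq0$ let $D_\lambda=\{F(u)<-\lambda\}$. As $F$ is nondecreasing, this set is either empty or of the form $\{u<t\}$ with $t\leq t_0$. Let $1/2\leq r<R\leq3/4$ and $r'=(r+R)/2$. The Caccioppoli inequality for $(t-u)_+$, which is at most $C$ in $B_{3/4}$, and H\"older's inequality give
\begin{equation}\label{cacc}
\int_{D_\lambda\cap B_{r'}}v^q\,dx\leq\frac C{(R-r)^q}\,|D_\lambda\cap B_R|.
\end{equation}

Given $\ell>0$, let $h=\min\{1,(-F(u)-\lambda)_+/\ell\}$. Then $\nabla h=-\ell^{-1}f(u)\nabla u$ in $\{0<h<1\}$, and $\nabla h=0$ a.e.\ elsewhere. We test \eqref{eq} with $h\zeta$, where $\zeta$ is a cut-off function between $B_r$ and $B_{r'}$. Using \eqref{cacc},
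\[
\int\big(f(u)h+v^q|\nabla h|\big)\zeta\,dx\leq\int hv^q|\nabla\zeta|\,dx\leq\frac C{(R-r)^p}\,|D_\lambda\cap B_R|.
\]
Moreover,
\[
\ell^{q/p}\,h|\nabla h|\leq f(u)h+v^q|\nabla h|.
\]
This is clear where $v\geq\ell^{1/p}$. Where $v<\ell^{1/p}$ it holds because $\ell^{q/p}|\nabla h|\leq\ell^{-1/p}f(u)v\leq f(u)$.

The function $h^2$ vanishes on at least half of $B_{1/2}$ and equals $1$ on $D_{\lambda+\ell}$. The Sobolev--Poincar\'e inequality in $W^{1,1}(B_r)$ therefore yields
\[
|D_{\lambda+\ell}\cap B_r|^{\frac{n-1}n}\leq\frac C{\ell^{q/p}(R-r)^p}\,|D_\lambda\cap B_R|.
\]
For $L>0$, let $d_i$ be the measure of $D_{L(1-2^{-i})}\cap B_{1/2+2^{-i-2}}$. We have obtained
\[
d_{i+1}\leq\big(C^{i+1}L^{-q/p}d_i\big)^{\frac n{n-1}},\qquad d_0\leq|B_1|.
\]
If $L$ is large enough, depending only on $n$ and $p$, then $d_i\to0$. Thus the open set $D_L\cap B_{1/2}$ has measure zero, and so it is empty.
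\end{proof}

\begin{thebibliography}{99}

\bibitem{C19} X. Cabr\'e, \emph{A new proof of the boundedness results for stable solutions to semilinear elliptic equations}, Discrete Contin. Dyn. Syst. 39 (2019); arXiv:1907.05253.

\bibitem{C22} X. Cabr\'e, \emph{H\"older regularity of stable solutions to semilinear elliptic equations up to $\R^9$: full quantitative proofs}, arXiv:2205.11352.

\bibitem{CCS} X. Cabr\'e, A. Capella, M. Sanch\'on, \emph{Regularity of radial minimizers of reaction equations involving the $p$-Laplacian}, Calc. Var. Partial Differential Equations 34 (2009), 475--494.

\bibitem{CFRS} X. Cabr\'e, A. Figalli, X. Ros-Oton, J. Serra, \emph{Stable solutions to semilinear elliptic equations are smooth up to dimension 9}, Acta Math. 224 (2020), 187--252.

\bibitem{CMS} X. Cabr\'e, P. Miraglio, M. Sanch\'on, \emph{Optimal regularity of stable solutions to nonlinear equations involving the $p$-Laplacian}, Adv. Calc. Var. 15 (2022); corrected version at arXiv:2006.01445.

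\bibitem{DS} L. Damascelli, B. Sciunzi, \emph{Regularity, monotonicity and symmetry of positive solutions of $m$-Laplace equations}, J. Differential Equations 206 (2004), 483--515.

\bibitem{FSV} A. Farina, B. Sciunzi, E. Valdinoci, \emph{Bernstein and De Giorgi type problems: new results via a geometric approach}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 7 (2008), 741--791.

\bibitem{GT} D. Gilbarg, N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{Hed} L. I. Hedberg, \emph{On certain convolution inequalities}, Proc. Amer. Math. Soc. 36 (1972), 505--510.

\bibitem{HZZ} L.-H. Huang, Y. Zhou, W. Zou, \emph{Interior regularity for stable solutions of semilinear elliptic equations with sign-changing nonlinearities}, arXiv:2610.21641.

\bibitem{KW} N. Kamburov, K. Wang, \emph{Nondegeneracy for stable solutions to the one-phase free boundary problem}, Math. Ann. 388 (2024).

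\bibitem{Lind} P. Lindqvist, \emph{Notes on the Stationary $p$-Laplace Equation}, Springer, 2019.

\bibitem{Luo} W. Luo, \emph{Stable solutions to $p$-Laplacian type equations with variable coefficients}, arXiv:2611.00730.

\bibitem{Mir} P. Miraglio, \emph{Boundedness of stable solutions to nonlinear equations involving the $p$-Laplacian}, J. Math. Anal. Appl. 489 (2020); arXiv:1907.13027.

\bibitem{Mod} L. Modica, \emph{A gradient bound and a Liouville theorem for nonlinear Poisson equations}, Comm. Pure Appl. Math. 38 (1985), 679--684.

\bibitem{NV} M. A. Navarro, S. Villegas, \emph{Sharp estimates of radial minimizers of $p$-Laplace equations}, arXiv:1412.1277.

\bibitem{PZZ} F. Peng, Y. R.-Y. Zhang, Y. Zhou, \emph{Optimal regularity \& Liouville property for stable solutions to semilinear elliptic equations in $\R^n$ with $n\geq10$}, arXiv:2105.02535.

\bibitem{SZ} P. Sternberg, K. Zumbrun, \emph{Connectivity of phase boundaries in strictly convex domains}, Arch. Rational Mech. Anal. 141 (1998), 375--400.

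\end{thebibliography}

\end{document}
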